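\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{conj}{Conjecture}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\newtheorem{defin}[thm]{Definition}
\newcommand{\bG}{{\mathbb G}}
\newcommand{\bT}{{\mathbb T}}
\newcommand{\bV}{{\mathbb V}}
\newcommand{\bW}{{\mathbb W}}
\newcommand{\bF}{{\mathbb F}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cZ}{{\mathcal Z}}
\newcommand{\sH}{{\mathsf H}}
\newcommand{\bt}{{\mathbf t}}
\newcommand{\ql}{\overline{\mathbb Q}_\ell}
\newcommand{\Kb}{\breve K}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\te}{\theta}
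\newcommand{\la}{\lambda}
\newcommand{\sg}{\sigma}
\newcommand{\eps}{\varepsilon}
\newcommand{\tens}{\otimes}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\rmin}{r_{\min}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title[Lusztig's construction for arbitrary Borel subgroups]{Deligne--Lusztig constructions for $p$-adic groups and arbitrary Borel subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Lusztig attached a set $X$ to an unramified elliptic maximal torus of a reductive $p$-adic group and a Borel subgroup containing it. He conjectured that $X$ has a homology theory in which each character of the torus in general position contributes in a single degree and yields an irreducible supercuspidal representation. We define this homology and prove the conjecture for every Borel subgroup and in every residue characteristic. We determine the degree and exhibit the representation as a compactly induced one. The representation does not depend on the Borel subgroup.
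\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

Fix a connected reductive group $\bG$ over a non-Archimedean local field $K$ with residue field $\bF_q$. Fix also an elliptic maximal torus $\bT\subset\bG$ that splits over the completed maximal unramified extension $\Kb$. Write $G,T$ for the groups of $\Kb$-points and $F$ for the Frobenius. For any Borel subgroup $B=TU$ of $G$, the group $G^F\times T^F$ acts on
\[
X=\bigl\{g\in G \bigm| g^{-1}F(g)\in F(U)\bigr\}\big/\bigl(U\cap F(U)\bigr).
\]
Up to $g\mapsto g^{-1}$ and a renaming of $B$, this is the set considered in \cite{Lu,Bo}.

\begin{conj}[Lusztig]
The set $X$ has homology groups $H_i(X)$ that are smooth representations of $G^F\times T^F$. If $\te$ is a character of $T^F$ in sufficiently general position, then exactly one of the spaces $H_i(X)[\te]$ is nonzero, and it is an irreducible supercuspidal representation of $G^F$.
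\end{conj}

Defining these groups and computing them are Problems 1 and 2 of Boyarchenko \cite{Bo}. We solve both for all $\bG$, $\bT$ and $B$ as above. The main result, Theorem \ref{t:main}, says that $H_i(X)[\te]$ vanishes unless $i$ is an explicit integer $d$, and that
\[
H_d(X)[\te]\cong\text{c-Ind}_{T^FP^F}^{G^F}\,\sg_\te .
\]
Here $P$ is the parahoric subgroup determined by $\bT$, and $\sg_\te$ is an irreducible representation independent of $B$.

If $q$ is at least the Coxeter number, ``general position'' means only that the Weyl group stabilizer of $\te$ is trivial (\S\ref{ss:characters}); all depths, including zero, are allowed. For smaller $q$ the same holds if $B$ satisfies the inequality (A) of \S\ref{ss:scheme}. For the remaining $B$ we ask in addition that $\te$ be deep and generic. Without that assumption we obtain, for those $B$, only admissibility and an Euler characteristic formula. Non-elliptic and ramified tori are not treated.

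Earlier cases of the conjecture concern pairs $(T,B)$ of Coxeter type. For division algebras see \cite{Lu,Bo,Ch1}, and for inner forms of $GL_n$ see \cite{CI}. For general Coxeter pairs, Ivanov \cite{Iv2} and Nie \cite{Ni} proved that $X$ is a disjoint union of translates of the analogous space for $P$, and the homology of $X$ is defined and computed through that decomposition. Ivanov \cite{Iv1} also showed that $X$ is an ind-scheme when the relative position of $B$ and $F(B)$ has minimal length in its twisted conjugacy class.

The spaces attached to $P$ have a large literature of their own. The closest results are Chan's work on the scalar product formula \cite{Ch2}, the concentration theorem of Ivanov and Nie \cite{IN} for convex $B$ and Howe-factorizable $\te$, and the intertwining formula of Liu, Nie and Yu \cite{LNY} for convex $B$ in every residue characteristic. Our representations are among those of \cite{LNY} (Remark \ref{r:yu}). What is new is the determination of the homology of the whole space $X$, with no hypothesis on the position of $B$. The proof does not use these results.

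The idea is to remove the quotient by $V=U\cap F(U)$ at the cost of adding the variables opposite to $V$. Thus we compare $X$ with
\[
\{g\in G\mid g^{-1}F(g)\in\bar U\cdot F(U)\},
\]
where $\bar U$ is opposite to $U$. On the $\te$-part the two sets of variables cancel, as in the composition of two opposite intertwining operators. The cohomology of the new space is carried by $G^FP$, and there we compute it with products of averaging operators. Such products were used for representations by Dat \cite{Da} and by Crisp, Meir and Onn \cite{CMO}; we use them for sheaves. The cancellation in rank one is a loop group version of arguments in \cite{DL,BDR}.

\subsection*{Organization}
Section \ref{s:notation} fixes notation. Section \ref{s:principles} extends the Deligne--Lusztig patterns of \cite{Bo} to loop groups and lists the rules for computing with them. Section \ref{s:patterns} applies these rules to two patterns. The homology of $X$ is defined in Section \ref{s:construction} and computed in Section \ref{s:main}. The longer proofs are gathered in Section \ref{s:proofs}.

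\section{Notation}\label{s:notation}

Let $\varpi$ be a uniformizer of $K$, let $\cO\subset\Kb$ be the ring of integers, and put $\cO^{(0)}=\cO^\times$ and $\cO^{(j)}=1+\varpi^j\cO$. Coefficients are in $\ql$, where $\ell\nmid q$. Schemes over $\overline\bF_q$ are perfect, and ``finite type'' is meant up to perfection. For a perfect $\overline\bF_q$-algebra $S$, let $\bW(S)$ be the ring of $\cO_K$-Witt vectors, which is $S[[\varpi]]$ in equal characteristic. We regard the $\Kb$-points of an affine variety as an ind-scheme, its loop space, whose $S$-points are the $\bW(S)[1/\varpi]$-points of the variety.

\subsection{Groups}
All Borel subgroups $B_1,B_2,\dots$ contain $T$. We write $U_j$ for the unipotent radical of $B_j$ and $\Phi(B_j)$ for its set of roots. A bar denotes the opposite subgroup. We put
\[
B'=F(B),\qquad U'=F(U),\qquad V=U\cap U'.
\]
Let $\Lambda$ be the cocharacter lattice, $T_R=\Lambda\tens\cO^{(R)}$ and $T_\infty=1$. By ellipticity, $\Lambda^F$ is central. We have $T^F=\varpi^{\Lambda^F}\times T_0^F$.

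Choose an $F$-fixed point $o$ in the extended apartment of $T$. Let $P\subset G$ be its parahoric subgroup, and let $P_+$ and $P_h$ ($h\ge1$) be its Moy--Prasad subgroups. Iwahori subgroups always contain $T_0$. We put $I(B_1)=(U_1\cap P)T_0P_+$. We also fix Iwahori subgroups $I_n$ such that the groups $U'\cap I_n$ increase and exhaust $U'$, and put $V_n=V\cap I_n$. The groups $\bar U'\cap I_n$ shrink to $1$.

If $g\in PnU_1$ with $n$ normalizing $T$, put $\nu_{B_1}(g)=n^{-1}o-o\in\Lambda_{\mathbb R}$. Thus $o+\nu_{B_1}(g)$ is the image of $g^{-1}o$ under the $U_1$-invariant retraction onto the apartment. We use three standard facts. The sets $Pn_1U\cap Pn_2\bar U$ are bounded. An element of $\bar U_1T_0U_1$ lies in $P$ only if its three factors do. Finally, over any discretely valued field,
\begin{equation}\label{e:cone}
\nu_{B_2}(g)-\nu_{B_1}(g)\in\sum_{\al\in\Phi(B_1)\setminus\Phi(B_2)}{\mathbb R}_{\ge0}\,\al^\vee .
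\end{equation}
Modulo the span of the coroots, $\nu_B$ is locally constant. The fibers of the resulting map will be called the \emph{sheets} of $G$.

\subsection{Characters}\label{ss:characters}
Let $\te$ be a smooth character of $T^F$ and $\te_0$ its restriction to $T_0^F$. Let $r\geq0$ be minimal with $\te(T_{r+1}^F)=1$. Let $\cL$ be the multiplicative local system on $T_0$ obtained from $\te_0$ and the Lang isogeny, with the sign convention that makes Lemma \ref{l:basic}(b) true. It is $F$-invariant.

\emph{Throughout the article $\te$ is assumed regular}: no nontrivial element of the absolute Weyl group fixes $\cL$. Equivalently, if $L$ is the splitting field of $\bT$, the character $\te\circ\mathrm{Nm}_{L/K}$ of $\bT(\cO_L)$ has trivial stabilizer.

In particular, for each root $\al$ the pullback of $\cL$ by $\al^\vee$ is nontrivial. Let $r_\al$ be the largest $j$ such that it is nontrivial on $\cO^{(j)}$, and put $\rmin=\min r_\al$. Put $d_\al=r_\al+1$ if $\al$ is a root of $P/P_+$, and $d_\al=r_\al$ otherwise. Define
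\[
d(B_1,B_2)=\sum_{\al\in\Phi(B_1)\setminus\Phi(B_2)}d_\al,\qquad d=d(B,B'),\qquad D=d(B,\bar B).
\]
The distance $d(\cdot,\cdot)$ is $F$-invariant, and $D-d$ is the sum of $d_\al$ over the roots of $V$.

\subsection{Integrals}\label{ss:integrals}
Let $\Gamma$ be $G$, $T_R$, or a unipotent group generated by root subgroups. A \emph{cylinder} $Z\subset\Gamma$ is the preimage of a locally closed subscheme of finite type of some $\Gamma/(\Gamma\cap P_h)$. A \emph{sheaf} on $Z$ is the pullback of a constructible complex from such a quotient. For large $h$ we put
\[
\int_Z\cF=R\Gamma_c\bigl(Z/(\Gamma\cap P_h),\cF\bigr)\bigl[2\dim(\Gamma\cap P)/(\Gamma\cap P_h)\bigr].
\]
Trace maps make this independent of $h$. The same definition applies to products of such groups, and in families. We write $\vol Z=\int_Z\ql$ and $\bt=\vol T_0$. Thus a ball of measure $q^{-j}$ has volume $\ql[2j]$. Degrees are homological: $\ql[i]$ lies in degree $i$. We write $M\sim M'$ if $M$ and $M'$ become isomorphic after tensoring each with a nonzero graded vector space.

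Apart from proper base change and the exact sequence of a closed subset, we use two things. The first is that a nontrivial multiplicative local system on a connected group has zero integral \cite[Lem.~6.2]{Bo}. The second is substitution: some coordinates are changed by a translation, a volume preserving automorphism or an isometry of a ball, depending on the other coordinates. Such a change descends to quotients of finite type once the other coordinates are taken to sufficiently high precision. Isomorphisms built from these operations hold in families and respect the evident actions of finite groups.

\section{General principles}\label{s:principles}

\subsection{Measures}
A \emph{measure} $m$ on $G$ consists of an increasing union $Y$ of cylinders, each closed in the next, a sheaf $\mathcal M$ on $Y$, and a morphism $y:Y\to G$ under which bounded sets have bounded preimages. A \emph{test family} is a sheaf $\Psi$ with bounded support on $S\times G$, where $S$ is a scheme of finite type. Then $\int\Psi\,dm=\int_Y\Psi(s,y)\tens\mathcal M$ is a sheaf on $S$. We identify measures whose integrals against test families are naturally isomorphic.

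The product of measures is their convolution, and $\de_y$ is the point mass at $y$. For a product $Y$ of subgroups, such as $U_1T_RU_2=(U_1\cap\bar U_2)\times T_R\times U_2$, we write $\de_Y$ for the measure given by $Y$ and by the sheaf $\cL$ on its torus factor, if there is one. The same notation is used for locally closed parts of $Y$.

\subsection{Deligne--Lusztig patterns for loop groups}
Let $Z\subset G$ be a cylinder with $P_hZ=Z$. Let $\Psi_h$ be the constant sheaf on
\[
\{(P_hg,y)\mid gyF(g)^{-1}\in P_h\}\subset (P_h\backslash Z)\times G,
\]
and let $H(Z;m)_h$ be the cohomology of $R\Gamma_c(P_h\backslash Z,\int\Psi_h\,dm)$.

By Lang's theorem, this is the normalized cohomology of the quotient of $\{(g,\eta)\in Z\times Y\mid g^{-1}F(g)=y(\eta)\}$ by $P_h^F$. Hence $H(Z;m)_h$ is the space of $P_h^F$-invariants in $H(Z;m):=\varinjlim_hH(Z;m)_h$. In general a subscript $h$ will denote $P_h^F$-invariants. Any $F$-stable Moy--Prasad group of positive depth may replace $P_h$. So $\ga\in G^F$ induces isomorphisms $H(Z;m)\to H(\ga Z;m)$, compatibly with products.

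For an unbounded locally closed set $Z=P_hZ$ we put $H(Z;m)_h=\varprojlim_EH(Z\cap E;m)_h$, where $E\subset G$ runs over the closed bounded $P$-stable subsets. The terms are finite dimensional, so the exact sequences of closed subsets survive the limit.

\begin{lem}\label{l:basic}
\begin{enumerate}[(a)]
\item If $ZP=Z$ and $m_1$ is carried by $P$, then $H(Z;m_1m_2)\cong H(Z;m_2F(m_1))$.
\item If $ZT_R=Z$ and $Y$ is $U_1U_2$ or $U_1U_2\cap P$, then
\[
H(Z;\de_{T_RY})\cong H(Z;\de_Y)[\te|_{T_R^F}]\tens\vol T_R .
\]
\end{enumerate}
\end{lem}

\begin{proof}
If $g^{-1}F(g)=y_1y_2$, then $(gy_1)^{-1}F(gy_1)=y_2F(y_1)$. This gives (a). For (b), the map $(g,t)\mapsto gt$ from the product of $T_R$ with the Lang preimage of $Y$ to the Lang preimage of $T_RY$ is a $T_R^F$-torsor. The sheaf $\cL$ is associated with this torsor, and $T_R^F$ acts trivially on $\vol T_R$.
\end{proof}

\subsection{A calculation in rank one}
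For a root $\be$, let $x_{\pm\be}$ be the parametrizations of the root subgroups given by a homomorphism $SL_2\to G$. Write $\de_\be^{\ge j}$ and $\de_\be^{=j}$ for the measures on $x_\be(\varpi^j\cO)$ and $x_\be(\varpi^j\cO^\times)$.

\begin{lem}\label{l:rank-one}
Let $m$ be a measure that is left invariant under $x_\be(\varpi^{-n}\cO)$ and transforms like $\de_{T_0}$ under left translation by $\be^\vee(\cO^{(r_\be)})$. Then
\begin{enumerate}[(a)]
\item $\de_\be^{\ge-n}\,\de_{-\be}^{=j}\,m=0$ for $j\le n+r_\be$;
\item $\de_\be^{\ge-n}\,\de_{-\be}^{\ge n+r_\be+1}\,m\cong e\,m[2d_\be]$, where $e$ is $\de_{-\be}^{\ge n+r_\be+1}$ shifted to have total mass $\ql$.
\end{enumerate}
\end{lem}

See \S\ref{ss:pf-rank-one} for the proof.

\subsection{Words}
Let $J$ be $P$ or an Iwahori subgroup. Let $e_{B_1}$ be $\de_{U_1\cap J}$ shifted to have total mass $\ql$. It commutes with $e_\te:=\de_{T_0}$. A \emph{$J$-word} is a measure
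\[
w=\br{B_1,\dots,B_j}=e_\te\,e_{B_1}\cdots e_{B_j}.
\]
Its \emph{length} is $|w|=\sum d(B_i,B_{i+1})$, where $d_\al$ is replaced by $r_\al$ if $J$ is an Iwahori subgroup. It is \emph{full} if two consecutive letters are opposite. Since $e_\te e_\te=\bt\tens e_\te$, the product of two words is $\bt$ times their concatenation.

\begin{lem}\label{l:words}
If two full $J$-words $w,w'$ have the same first letter and the same last letter, then $w\cong w'\bigl[|w|-|w'|\bigr]$.
\end{lem}

In particular, a full $P$-word $w$ ending in $B_1$ can be written so as to end in $\bar B_1,B_1$. It then has a full $I(B_1)$-word as a right factor, and $w\sim w\eps$, where $\eps$ is the $I(B_1)$-word $\br{B_1,\bar B_1,B_1}$. The same holds on the left.

\begin{lem}\label{l:mackey}
\begin{enumerate}[(a)]
\item Let $w_1,w_2$ be full words for Iwahori subgroups $J_1,J_2$. Then $w_1\de_yw_2=0$ for $y\notin J_1TJ_2$.
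\item Take $J=P$ and $y\in P$. Then $\br{B_1}\,\de_y\br{\bar B_1,B_1}=0$ unless $y\in U_1T_0\bar U_1$. For $y=ut\bar u$ it is $\bt\tens\cL(t)^{-1}\tens\br{B_1,\bar B_1,B_1}$, as a family in $y$.
\end{enumerate}
\end{lem}

\begin{lem}\label{l:unbounded}
If $w$ is a full $J$-word beginning with $B_2$, then $\de_{U_1T_0U_2}\,w\sim\de_{U_1T_0}\,e_{B_1}w$. In particular, this measure is carried by $U_1J$.
\end{lem}

These three lemmas are proved in \S\S\ref{ss:pf-words}--\ref{ss:pf-unbounded}. Inversion in $G$, written $m\mapsto m^\iota$, reverses words and replaces $\te$ with $\te^{-1}$. So each lemma has a mirror image.

\section{Two patterns without a quotient}\label{s:patterns}

\subsection{The parahoric subgroup}
Put $\Sigma_\te=H(P;\de_{\bar UU\cap P})[\te_0]$. Its $P_h^F$-invariants are the $\te_0$-part of the homology of a smooth variety, the Lang preimage in $P/P_h$ of the image of $\bar UU\cap P$.

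\begin{thm}[see \S\ref{ss:pf-parahoric}]\label{t:parahoric}
\begin{enumerate}[(a)]
\item We have $\Sigma_\te=\sg_\te[2D-d]$ for an irreducible representation $\sg_\te$ of $P^F$ that does not depend on $B$.
\item Extend $\sg_\te$ to $T^FP^F=\varpi^{\Lambda^F}\times P^F$ by means of $\te$. Then $\pi_\te:=\text{\rm c-Ind}_{T^FP^F}^{G^F}\sg_\te$ is irreducible and supercuspidal.
\item The representation $\sg_\te$ occurs exactly once in $H(P;\de_{U'\cap P})[\te_0]$.
\end{enumerate}
\end{thm}

\begin{rem}\label{r:yu}
The space in (c) is the homology of the usual parahoric Deligne--Lusztig variety. For convex $B$ its Euler characteristic is irreducible up to sign \cite[Cor.~1.2]{LNY}, so it equals $\pm\sg_\te$. The descriptions of that character in terms of Yu's construction, discussed in \cite{IN,CO}, therefore apply to $\pi_\te$ under the hypotheses made there.
\end{rem}

\subsection{The loop group}
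For $Z=ZT_0$ we abbreviate
\[
\sH(Z)=H(Z;\de_{\bar UU'})[\te_0].
\]
From now on $Y=\bar UT_0U'$, so that $H(Z;\de_Y)=\bt\tens\sH(Z)$.

\begin{prop}[see \S\ref{ss:pf-loop}]\label{p:loop}
For every sheet $G^\kappa$ and every $h$, there is a $P^F$-equivariant isomorphism
\[
\sH(G^\kappa)_h\cong\Bigl(\prod_{\ga\in(G^\kappa\cap G^F)/P^F}\ga\sg_\te\Bigr)_h[2D-d].
\]
\end{prop}

\section{Lusztig's construction for an arbitrary Borel subgroup}\label{s:construction}

\subsection{The scheme structure}\label{ss:scheme}
Choose finitely many generators $\mu_a$ of the monoid of $B$-dominant weights. Let $v_a$ be a highest weight vector in the Weyl module $E_a$ of weight $\mu_a$, and let $v_a'\in E'_a$ be its transform by $F$. Let $\bV$ be the algebraic group underlying $V$. Since $UU'$ is closed, the map $g\mapsto(x,x')=(gv_a,gv'_a)_a$ embeds $\bG/\bV$ as a closed subvariety of $\prod(E_a\setminus0)\times\prod(E_a'\setminus0)$. Let $\overline O$ be its closure in $\prod E_a\times\prod E_a'$. The point $o$ defines $P$-invariant valuations on these modules with
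\[
\val(gv_a)=\br{\mu_a,\nu_B(g)},\qquad\val(gv_a')=\br{F\mu_a,\nu_{B'}(g)}.
\]

A \emph{box} is a set $Q=\{\nu\mid c_a\le\br{\mu_a,\nu}\le c'_a\}$. Its \emph{width} is $\max(c'_a-c_a)$, and it is \emph{thin} if the width is $0$. Put $G_Q=\nu_B^{-1}(Q)$. Let $O_Q$ be the part of the loop space of $\overline O$ where $\val x_a$ and $\val x'_a$ lie in $[c_a,c'_a]$ for all $a$. It is a quasi-compact scheme; the lower bounds are closed conditions and the upper bounds are open ones.

Let $X_Q\subset O_Q$ be the closed subscheme $x'=F(x)$. Its points are the points of $X$ represented in $G_Q$. Taking the union first over $c'$ and then over $c$ makes $X$ an ind-scheme. More generally, for $0\le R\le\infty$, let $X_Q^R\subset O_Q$ be the set where $F(x)\in x'T_R$. This is the image of $\{g\in G_Q\mid g^{-1}F(g)\in T_RU'\}$, and $X_Q^\infty=X_Q$.

\begin{defin}
Let $\Xi\subset O_Q$ be locally closed and constructible, with preimage $\widetilde\Xi\subset G$. A \emph{slice} for $\Xi$ is a cylinder $Z$, together with an $n$, such that $ZV_n=Z$ and $Z\times^{V_n}V\to\widetilde\Xi$ is an isomorphism.
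\end{defin}

Given a slice, the sets $ZV_{n'}$ with $n'\ge n$ are slices, and every bounded subset of $\widetilde\Xi$ lies in one of them. Hence two slices agree after enlargement. Likewise, if a subgroup of $P\times T_0$ preserves $\Xi$, it preserves all large slices.

We shall need the following condition, which is essentially the affineness criterion of \cite[9.7]{DL}.
\begin{itemize}
\item[(A)] There is a weight $\mu$ such that $q\mu-F\mu$ is strictly $B$-dominant, and $\br{\mu,\al^\vee}\ge0$ for all $\al\in\Phi(B)$ with $F\al\notin\Phi(B)$.
\end{itemize}
If $q$ is at least the Coxeter number of each simple factor, then $\mu=2\rho$ satisfies (A) for every $B$.

\begin{lem}[see \S\ref{ss:pf-slices}]\label{l:slices}
\begin{enumerate}[(a)]
\item If all $\val x_a$ and $\val x'_a$ are constant on $\Xi$, then $\Xi$ has a slice.
\item Suppose that $R$ exceeds the width of $Q$, or that $R\ge1$ and {\rm(A)} holds. Then $X_Q^R$ lies in a closed constructible set $\Xi\subset O_Q$ that is stable under $P^F\times T_RT_0^F$ and has a slice.
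\end{enumerate}
\end{lem}

\subsection{Definition of homology groups}\label{ss:homology}
Let $C\subset X_Q$ be locally closed and constructible. By the lemma with $R=\infty$, we have $C=X_Q\cap\Xi$ for some $\Xi$ with a slice $(Z,n)$. Put
\[
H(C)=H(Z;\de_{U'})\tens(\vol V_n)^{-1}.
\]
The first factor depends only on the set $\{g\in Z\mid g^{-1}F(g)\in U'\}$, which is a $V_n$-torsor over $C$. For $n'\ge n$, consider the projection $Z\times V_{n'}\to Z$ and the multiplication $Z\times V_{n'}\to ZV_{n'}$. The latter changes $u=g^{-1}F(g)$ by the translation $u\mapsto v^{-1}uF(v)$ of $U'$. The trace maps of these two fibrations identify the groups defined by $Z$ and by $ZV_{n'}$, transitively in $n'$.

So $H(C)$ is independent of the choices. It is covariant for open inclusions, contravariant for closed ones, and functorial for $G^F\times T^F$. It also has the usual exact sequences.

\begin{defin}
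The homology $H(X)=\bigoplus H_i(X)[i]$ is the $T^F$-smooth part of
\[
\varinjlim_h\ \varprojlim_{c\to-\infty}\ \varinjlim_{c'\to+\infty}H(X_Q)_h .
\]
\end{defin}

Translation by $G^F\times T^F$ replaces the index families by cofinal ones, and so does a change of the $\mu_a$. Hence the $H_i(X)$ are canonically defined smooth representations of $G^F\times T^F$. No condition on $q$ or $B$ is needed for this.

\begin{rem}
For the image $C$ of $\{g\in P\mid g^{-1}F(g)\in U'\}$ in $X$, the degree $i$ part of $H(C)_h$ is $H_c^{2\dim-i}$ of the corresponding variety in $P/P_h$. This is Lusztig's normalization. When $X$ is a disjoint union of translates of $C$, we recover the definition of \cite[\S4.4]{Bo}, with the smooth part of the product over the translates in place of their sum. This change makes $\te$-eigenspaces nonzero when the center is not compact.
\end{rem}

\section{Calculation of the homology}\label{s:main}

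\subsection{The main theorem}

\begin{thm}\label{t:main}
There is a constant $C_0$, depending only on $\bG$ and $\bT$, with the following property. Let $B$ be any Borel subgroup containing $T$ and let $\te$ be regular. Assume either {\rm(A)}, which is automatic when $q$ is at least the Coxeter number, or
\begin{itemize}
\item[(B)] $\rmin\ge C_0\,(r-\rmin+1)$.
\end{itemize}
Then $H_i(X)[\te]=0$ for $i\ne d$, and $H_d(X)[\te]$ is the irreducible supercuspidal representation $\pi_\te$.

If neither condition is assumed, the $H_i(X)[\te]$ are still admissible, and $\sum(-1)^iH_i(X)[\te]_h=(-1)^d(\pi_\te)_h$ as virtual representations of $P^F$ for all $h$.
\end{thm}

\begin{rem}
Among the characters of $T_0^F$ of depth at most $r$, the proportion that are regular and satisfy (B) tends to $1$ as $r\to\infty$, provided that no coroot is divisible in $\Lambda$ by $\operatorname{char}K$. Indeed, a character that fails is trivial on one of finitely many subgroups of $T_0^F/T_{r+1}^F$ whose orders tend to infinity. The proviso is vacuous unless $\operatorname{char}K=2$.
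\end{rem}

\begin{example}
For the division algebra of \cite{Bo}, the group $P$ is an Iwahori subgroup and $d=\sum_{j=2}^nr_{e_1-e_j}$. Condition (A) holds for all $q$ with $\mu=2\rho$. For regular $\te$ we recover the degrees $n-n/m$ and $2$ of \cite[Thms.~5.3 and 5.20]{Bo}. At the other extreme, suppose that $F$ acts on the roots by $-1$. Then (A) again holds for all $q$, and $d=D$.
\end{example}

\subsection{Three ingredients}
The first result says that at a fixed level only a bounded part of each sheet contributes. The constants below depend only on $\bG$ and $\bT$.

\begin{prop}[see \S\ref{ss:pf-finite}]\label{p:finite}
There is a constant $C_1$ such that, for each $F$-stable sheet $G^\kappa$ and each $h>r$, there is a box $Q_h$ of width at most $C_1(h-\rmin)$ with $G_{Q_h}\subset G^\kappa$ and
\[
\sH(G_{Q_h})_h\cong\sH(G^\kappa)_h .
\]
Moreover, $\sH(G_Q)_h=0$ for every thin box $Q\not\subset Q_h$ with $G_Q\subset G^\kappa$.
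\end{prop}

The second is the comparison announced in the Introduction.

\begin{prop}[see \S\ref{ss:pf-compare}]\label{p:compare}
Suppose that $Q$ is thin, or that its width is less than $\rmin$, or that {\rm(A)} holds. Then, as graded representations of $P^F$,
\[
\sH(G_Q)\cong H(X_Q)[\te_0][2D-2d].
\]
\end{prop}

The third is needed only under hypothesis (B).

\begin{prop}[see \S\ref{ss:pf-depth}]\label{p:depth}
There is an integer $C_2\ge1$ such that every irreducible subquotient of $H_i(X)[\te]$ has a nonzero vector fixed by $P^F_{r+C_2}$.
\end{prop}

Theorem \ref{t:main} is deduced from these in \S\ref{ss:pf-main}.

\section{Proofs}\label{s:proofs}

\subsection{Proof of Lemma \ref{l:rank-one}}\label{ss:pf-rank-one}
Let $M$ be the measure in (a). We have
\[
x_{-\be}(a)\,\be^\vee(c)=x_\be\Bigl(\frac{c-1}{ac}\Bigr)\,x_{-\be}(ac)\,x_\be\Bigl(\frac{c^{-1}-1}{ac}\Bigr).
\]
For $a\in\varpi^j\cO^\times$ and $c\in\cO^{(r_\be)}$, both outer arguments lie in $\varpi^{-n}\cO$. Insert $\be^\vee(c)$ in front of $m$ and integrate over $c\in\cO^{(r_\be)}$. By the identity above, the result is $M\tens\vol\cO^{(r_\be)}$. By the equivariance of $m$, it is $M$ times the integral of a nontrivial multiplicative local system. So $M=0$.

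For (b), put $c=1+za$. Then
\[
x_\be(z)\,x_{-\be}(a)=x_{-\be}(a/c)\,\be^\vee(c)\,x_\be(z/c).
\]
In the given range $c\in\cO^{(r_\be+1)}$, so $m$ absorbs the last two factors. The map $a\mapsto a/c$ is an isometry of the ball. Finally, the product of the volumes of the two balls is $\ql[2d_\be]$. \qed

\subsection{Proof of Lemma \ref{l:words}}\label{ss:pf-words}
Say that $B_2$ is \emph{between} $B_1$ and $B_3$ if it lies on a minimal gallery joining them. Then $U_2=(U_2\cap U_1)(U_2\cap U_3)$, so $e_{B_1}e_{B_2}e_{B_3}=e_{B_1}e_{B_3}$. Inserting or deleting such a letter does not change the length. Every Borel subgroup is between two opposite ones, so
\begin{equation}\label{e:flip}
\br{B_1,\bar B_1,B_2}=\br{B_1,\bar B_2,\bar B_1,B_2}=\br{B_1,\bar B_2,B_2}.
\end{equation}
Call this word $W(B_1,B_2)$. A full word arises from some $W(B_1,\bar B_1)$ by adding letters on both sides. By symmetry it suffices to show that $W(B_1,B_2)e_{B_3}$ is $W(B_1,B_3)$ shifted by the difference of lengths. Inserting a minimal gallery, we may assume that $B_2$ and $B_3$ are adjacent.

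If $B_2$ is between $\bar B_1$ and $B_3$, we delete it. Otherwise $B_3$ is between $\bar B_1$ and $B_2$, and \eqref{e:flip} gives
\[
W(B_1,B_2)e_{B_3}=\br{B_1,\bar B_1,B_3,B_2,B_3}=\br{B_1,\bar B_3,B_3,B_2,B_3}.
\]
Let $\be$ be the root of $B_3$ that is not a root of $B_2$, and let $N=U_2\cap U_3$. Let $e_{\pm\be}$, $e_N$ and $e_{\bar N}$ be the normalized measures on the corresponding subgroups of $J$. The last two commute with $e_{\pm\be}$, so
\[
\br{\bar B_3,B_3,B_2,B_3}=e_{\bar N}e_N\,e_{-\be}\,(e_\be e_{-\be}e_\be e_\te).
\]
By Lemma \ref{l:rank-one}, the bracket is $e\,e_\be e_\te$ shifted by twice the length of $\br{B_2,B_3}$. The measure $e_{-\be}$ absorbs $e$, and the claim follows. \qed

\subsection{Proof of Lemma \ref{l:mackey}}
Let $e'$ be the conjugate of $e_\te$ by a nontrivial Weyl group element. By regularity, $e'\de_te_\te=0$ for $t\in T_0$. Suppose that $J_1,J_2,B_2$ satisfy
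\begin{equation}\label{e:adapted}
J_1J_2=(U_2\cap J_1)\,T_0\,(\bar U_2\cap J_2).
\end{equation}
We claim that, for every full $J_2$-word $w_2$,
\begin{equation}\label{e:core}
e'\,\de_{U_2\cap J_1}\,\de_y\,w_2=0\qquad\text{for all }y\in J_1J_2 .
\end{equation}
By Lemma \ref{l:words} we may assume that the second letter of $w_2$ is $\bar B_2$. The first letter can be absorbed into $y$, and then \eqref{e:adapted} reduces us to $e'\de_te_\te=0$.

Given $J_1$ and $J_2$, there is a $B_2$ with $U_2\cap J_1\supset U_2\cap J_2$ and $\bar U_2\cap J_1\subset\bar U_2\cap J_2$: take the chamber containing a generic vector joining the two alcoves, with the appropriate orientation. It satisfies \eqref{e:adapted}. If $J_1=J_2$, any $B_2$ will do.

For (a), let $y\in J_1nJ_2$ with $n$ normalizing $T$ and $n\notin T$. Conjugating $w_1$ by $n$, we may assume that $y\in J_1J_2$ and that $w_1$ is built with $e'$. Choose $B_2$ as above and make it the next to last letter of $w_1$. Absorb the last letter into $y$ and apply \eqref{e:core}.

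For (b), put $I=I(\bar B_1)$. The group $P$ is the union of the sets $(U_1\cap P)nI$, with $n\in P$ normalizing $T$. For $n\notin T$, apply \eqref{e:core} with $J_1=J_2=I$ and $B_2=n^{-1}B_1n$. For $y=ut\bar u$, the factors $u$ and $\bar u$ are absorbed, and $e_\te\de_t=\cL(t)^{-1}\tens e_\te$. \qed

\subsection{Proof of Lemma \ref{l:unbounded}}\label{ss:pf-unbounded}
We use induction on the gallery distance from $B_1$ to $B_2$. Let $B_3$ be adjacent to $B_2$ and closer to $B_1$. Let $\be$ be the root of $B_2$ that is not a root of $B_3$. Then $U_1T_0U_2=U_1T_0U_3\times x_\be(\Kb)$.

The measure $\de_{U_1T_0U_3}$ absorbs $e_{-\be}$ on the right. We may assume that $w$ begins with $B_2,\bar B_2$, so that it has $e_\be e_{-\be}e_\te$ as a left factor. A shell $\de_\be^{=j}$ outside $J$ absorbs $e_\be$, and $e_{-\be}\de_\be^{=j}e_{-\be}e_\te=0$ by Lemma \ref{l:rank-one}(a). So only $x_\be(\Kb)\cap J$ contributes. Hence $\de_{U_1T_0U_2}w\sim\de_{U_1T_0U_3}e_{B_3}w$, and we conclude by induction and Lemma \ref{l:words}. \qed

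\subsection{Proof of Theorem \ref{t:parahoric}}\label{ss:pf-parahoric}
Words are $P$-words unless we say otherwise. Put $A=\br{\bar B,B}$, so that $H(P;A)=\bt\tens\Sigma_\te$.

\subsubsection*{Step 1}
Let $w$ be a full word from $B_1$ to $B_j$. Since $w=e_{B_1}w=we_{B_j}$, Lemma \ref{l:basic}(a) gives
\[
H(P;w)\cong H(P;we_{F(B_1)})\cong H(P;e_{F^{-1}(B_j)}w).
\]
The last two words have the same length $l=|w|+d(B_j,F(B_1))$. By Lemma \ref{l:words}, $H(P;w)[-l]$ depends only on $B_1$, and also only on $B_j$. So it is independent of $w$.

For $A$ and for $\br{B,\bar B}$ we have $l=2D-d$. Thus $\Sigma_\te[d-2D]$ is independent of $B$, and $H(P;A^\iota)=\bt\tens\Sigma_{\te^{-1}}$.

\subsubsection*{Step 2}
Call a measure \emph{smooth} if it is given by a sheaf on a cylinder in $G$, its density. Smooth measures form an ideal among bounded measures, and full words are smooth. Let $\tr(m)$ be the stalk of the density at $1$. It is invariant under cyclic permutation of factors. We have $\tr\br{B_1,\bar B_1,B_1}=\tr\br{B_1,\bar B_1}=\ql$. Hence $\tr(w)=\ql[|w|-2D]$ for every full word whose first and last letters agree.

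Let $m_1,m_2$ be measures on $P$ with $m_2$ smooth, and let $\ga\in G^F$. The map $(g_1,g_2)\mapsto(y,k)=(g_1^{-1}F(g_1),g_1^{-1}g_2)$ identifies $P^F\backslash(P\times P\ga P)$ with $P\times P\ga P$. We have $g_2^{-1}F(g_2)=k^{-1}yF(k)$. Therefore
\begin{equation}\label{e:pairing}
\bigl(H(P;m_1^\iota)\tens H(P\ga P;m_2)\bigr)^{P^F}\cong\int_{k\in P\ga P}\tr\bigl(m_1\,\de_k\,m_2\,\de_{F(k)^{-1}}\bigr).
\end{equation}
For $k\in P$, Lemma \ref{l:mackey}(b) gives
\begin{equation}\label{e:rank1}
A\,\de_k\,A\cong\bt\tens A(k^{-1})\tens\br{\bar B,B,\bar B,B},
\end{equation}
where $A(\cdot)$ is the density of $A$. So for $\ga=1$ and $m_1=m_2=A$, the right side of \eqref{e:pairing} is
\[
\bt\tens\tr\bigl(\br{\bar B,B,\bar B,B}F(A)\bigr)=\bt^{\tens2}\tens\tr\br{\bar B,B,\bar B,B,\bar B',B',\bar B}.
\]
The last word has length $6D-2d$. We conclude that
\begin{equation}\label{e:norm}
(\Sigma_{\te^{-1}}\tens\Sigma_\te)^{P^F}\cong\ql[4D-2d].
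\end{equation}
The same computation with $m_1=\br{B'}$ and $m_2=\br{\bar B',B'}$ shows that
\begin{equation}\label{e:once}
\dim\bigl(H(P;\de_{U'\cap P})[\te_0^{-1}]\tens\Sigma_\te\bigr)^{P^F}=1 .
\end{equation}

\subsubsection*{Step 3}
Formula \eqref{e:norm} does not by itself exclude constituents of one factor whose duals are absent from the other. We now show that if an irreducible $\rho$ occurs in $\Sigma_{\te^{-1}}$, then $\rho^\vee$ occurs in $\Sigma_\te$.

Work on a quotient $P/P_h$ with $h$ large. The pushforward of $\ql$ by the Lang map is $\bigoplus\rho\tens\cF_\rho$. Regard $\cF=\cF_\rho$ and $\cF^\dagger=(\cF^\vee)^\iota$ as smooth measures. Then $\tr(\cF w)$ is the multiplicity space of $\rho$ in $H(P;w^\iota)$, and $\tr(\cF^\dagger w)$ is that of $\rho^\vee$ in $H(P;w)$. The equivariance of the Lang map gives, for all measures $m$ on $P$,
\[
m\cF\cong\cF F(m),\qquad F(m)\cF^\dagger\cong\cF^\dagger m .
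\]

It follows that $M=\cF\cF^\dagger\cF$ is equivariant for $F$-conjugation, so its pullback by the Lang map is constant. Hence $M$ is a sum of shifts of sheaves $\cF_{\rho'}$. We claim that $\cF$ is among them. As $\tr(\cF_{\rho'}\cF^\dagger)=0$ for $\rho'\not\cong\rho$, it is enough to show that $\tr(M\cF^\dagger)\ne0$.

Let $f$ be the trace function of $\cF$ on $(P/P_h)^F$. Since $\cF$ has finite monodromy, the trace function of $\cF^\dagger$ is $f^\dagger(y)=\overline{f(y^{-1})}$. The trace of Frobenius on $\tr(M\cF^\dagger)$ is therefore a positive multiple of $\sum_y|(f*f^\dagger)(y)|^2$. This is nonzero because $f(1)=\dim\rho$, which proves the claim.

Now compute $\tr(\cF A\cF^\dagger A\cF A)$ in two ways. By \eqref{e:rank1} it is
\[
\sim\tr(\cF A)\tens\tr(\cF^\dagger A)\tens\tr(\cF A).
\]
By the commutation rules it equals $\tr\bigl(M\,F(A)\,A\,F^{-1}(A)\bigr)$. This has a shift of $\tr(\cF w)$ as a summand, for some full word $w$. If $\tr(\cF A)\ne0$, then $\tr(\cF w)\neq0$ by Step 1. Hence $\tr(\cF^\dagger A)\ne0$, as required.

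The same holds with $\te$ and $\te^{-1}$ exchanged. By \eqref{e:norm}, we get $\Sigma_\te=\sg_\te[i]$ and $\Sigma_{\te^{-1}}=\sg_\te^\vee[i']$, with $\sg_\te$ irreducible and $i+i'=4D-2d$. Part (c) follows from \eqref{e:once} applied to $\te^{-1}$.

\subsubsection*{Step 4}
Steps 1 and 2 hold over a large finite field, with each shift $[2j]$ read as $[2j](j)$. So the product of the Frobenius eigenvalues on the two multiplicity lines has weight $-(4D-2d)$. Take $\rho=\sg_\te^\vee$. The spaces $\tr(\cF A)$ and $\tr(\cF^\dagger A)$ are integrals of mutually dual local systems with finite monodromy, so their Frobenius traces are complex conjugate. The trace on $\bt$ is a nonzero rational number. Hence both eigenvalues have weight $-(2D-d)$.

By Deligne's theorem \cite[3.3.1]{De}, the weights in degree $i$ are at most $-i$. So $i$ and $i'$ are at most $2D-d$, and both must equal $2D-d$. This proves (a).

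\subsubsection*{Step 5}
Suppose that $\ga\in G^F$ intertwines $\sg_\te|_{P^F}$. Take for $m_1$ a full word from $B'$ to $B$, and for $m_2$ a full word from $B$ to $B'$. The left side of \eqref{e:pairing} is nonzero, so the integrand is nonzero at some $k\in P\ga P$.

Let $I=I(B)$ and let $\eps$ be the $I$-word $\br{B,\bar B,B}$. Then $m_1\sim m_1\eps$ and $m_2\sim\eps m_2\sim m_2F(\eps)$. By Lemma \ref{l:mackey}(a), $k\in ItI$ for some $t\in T$.

The measure $M=\eps\de_km_2$ is carried by $ItP$. Since $M\sim\eps MF(\eps)$, the same lemma shows that it is carried by $ITF(I)$. Distinct elements of $T/T_0$ give distinct classes in $I\backslash G/P$, so $M$ is carried by $ItF(I)$. As $\tr(M\de_{F(k)^{-1}}m_1)\ne0$, this set meets $PF(k)\subset PF(t)F(I)$. Thus $t\equiv F(t)$ modulo $T_0$. Since $\Lambda^F$ is central, $\ga\in T^FP^F$.

The standard criterion \cite[11.4]{BH} now gives (b). In particular $\pi_\te$ is admissible, and it coincides with the full smooth induction. \qed

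\subsection{Proof of Proposition \ref{p:loop}}\label{ss:pf-loop}
Put $w=\br{B,\bar B}$ and $I=I(\bar B)$. By Lemma \ref{l:unbounded}, $w\de_YF(w)\sim w\de_{\bar UT_0}w'$, where $w'$ is a full word beginning with $\bar B$. By Lemma \ref{l:mackey}(a), only $\bar UT_0\cap ITI$ contributes. Now $I\bar U\subset UT_0\bar U$ and $tI\subset UtT_0\bar U$, so this intersection lies in $I$. Hence $w\de_YF(w)$ is carried by $P$. In other words, $wmF(w)=0$ for $m=\de_{Y\setminus P}$.

Let $E$ be closed and bounded with $PEP=E$. Lemmas \ref{l:basic}(a) and \ref{l:words} give
\begin{align*}
0=H(E;wmF(w))&\cong H(E;wwm)\\
&\sim H(E;e_Bm)\cong H(E;me_{B'})=H(E;m).
\end{align*}
So we may replace $\bar UU'$ by $\bar UU'\cap P$ in the definition of $\sH(E)$. The Lang preimage of $P$ is the disjoint union of the cosets $\ga P$ with $\ga\in G^F/P^F$. Finally,
\[
H(P;\de_{Y\cap P})=H(P;\br{\bar B,B'})\cong H(P;\br{B,\bar B})=\bt\tens\sg_\te[2D-d].
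\]
Passing to the limit over $E$ completes the proof. \qed

\subsection{Proof of Lemma \ref{l:slices}}\label{ss:pf-slices}
Call an $S$-point of $O_Q$ \emph{unimodular} if all the vectors $x_a,x'_a$ are unimodular over $\bW(S)[1/\varpi]$. It is then a point of $\bG/\bV$ over that ring. It lifts to $\bG$, because $\bV$ is split unipotent.

If all points of $\Xi$ are unimodular, then $\widetilde\Xi\to\Xi$ is a $V$-torsor with sections over a finite affine cover. The transition functions lie in some $V_n$, so the $V_n$-translates of the sections form a slice. A vector of constant valuation is unimodular, which proves (a). We turn to (b).

\subsubsection*{Step 1}
Let $C$ be an algebraically closed field, complete for a rank one valuation $v$. Take an $\cO_C$-point of $O_Q$ whose generic point lies in $X_Q^R$. We show that it is unimodular and that its special point lies in $X_Q^R$.

We use the following facts \cite[Ch.~2]{FF}, which in equal characteristic amount to Weierstrass preparation. An element of $\bW(\cO_C)$ having a unit among its coefficients is the product of a unit, a power of $\varpi$, and finitely many elements $\xi=\varpi-[z]$ with $0<v(z)<\infty$. Each such $\xi$ generates a maximal ideal of $\bW(\cO_C)[1/\varpi]$ and defines a discrete valuation $\operatorname{ord}_\xi$. The numbers $v(\xi):=v(z)$ are the slopes of the Newton polygon.

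Write $x_a$ as $f_a$ times a unimodular vector, where $f_a$ is a product of elements $\xi$. Define $f'_a$ from $x_a'$ in the same way. Comparing valuations at the generic and special points shows that the number of factors of $f_a$, and of $f'_a$, is at most the width of $Q$.

For each $\xi$, the Iwasawa decompositions for $\operatorname{ord}_\xi$ give $\la_\xi,\la'_\xi\in\Lambda$ with
\[
\operatorname{ord}_\xi f_a=\br{\mu_a,\la_\xi},\qquad\operatorname{ord}_\xi f'_a=\br{F\mu_a,\la'_\xi}.
\]
So $\la_\xi$ lies in the cone of positive coroots for $B$, and $\la'_\xi$ lies in that for $B'$. By \eqref{e:cone}, $\la'_\xi-\la_\xi$ is a nonnegative combination of the coroots of $\Phi(B)\setminus\Phi(B')$. It follows that $\la_\xi=0$ if and only if $\la'_\xi=0$.

We have $F(x_a)=t_ax'_a$ with $t_a\in1+\varpi^R\bW(C)$. Proportional unimodular vectors differ by a unit, so
\begin{equation}\label{e:zeros}
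F(f_a)\,u_a=t_af'_a,\qquad u_a\in\bW(\cO_C)^\times .
\end{equation}

Suppose that $R$ exceeds the width. Then $F(f_a)u_a$ and $f'_a$ agree modulo $\varpi^R$ and have a unit coefficient in degree less than $R$. So they have the same Newton polygon. Thus the finite set $\{v(\xi)\mid\la_\xi\ne0\}$ is stable under multiplication by $q$, and it must be empty.

Suppose instead that $R\ge1$ and (A) holds. Put $\la=\sum v(\xi)\la_\xi$ and $\la'=\sum v(\xi)\la'_\xi$. Reducing \eqref{e:zeros} modulo $\varpi$ gives $q\br{\mu,\la}=\br{F\mu,\la'}$ for each $\mu=\mu_a$, hence for all weights $\mu$. For $\mu$ as in (A) we have $\br{F\mu,\la'-\la}\le0$. So $\br{q\mu-F\mu,\la}\le0$, and again all $\la_\xi$ vanish.

In both cases the point is unimodular and $t_a=u_a\in1+\varpi^R\bW(\cO_C)$, as claimed.

\subsubsection*{Step 2}
The set $X_Q^\infty$ is closed. For finite $R$, the set $X_Q^R$ is constructible in the closed subscheme where $F(x_a)\wedge x_a'=0$ for all $a$. A constructible set that is stable under specialization along rank one valuation rings is closed. So $X_Q^R$ is closed, by Step 1.

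We claim that every $S$-point of $X_Q^R$ is unimodular. Otherwise one of the vectors vanishes modulo a maximal ideal of the Banach ring $\bW(S)[1/\varpi]$. It then vanishes under a continuous homomorphism to a complete algebraically closed field $C^\sharp$. Let $C$ be the tilt of $C^\sharp$. By the adjunction between $\bW$ and tilting \cite[\S2.1]{FF}, this homomorphism factors through $\bW(\cO_C)[1/\varpi]$ via a map $S\to\cO_C$. This contradicts Step 1.

\subsubsection*{Step 3}
Truncate the coordinates of $O_Q$ modulo $\varpi^j$. Let $\Xi_j$ be the preimage of the closure of the image of $X_Q^R$. These closed constructible sets are stable under $P^F\times T_RT_0^F$, and their intersection is $X_Q^R$.

Over an affine open subset of $O_Q$, choose linear forms taking the value $1$ on the vectors $x_a,x'_a$ along $X_Q^R$. Lift these forms to the open subset. Finitely many equations express that their values lie in $1+\varpi\bW$. These equations hold on $\Xi_j$ for large $j$. Since $O_Q$ is quasi-compact, all points of some $\Xi_j$ are unimodular. \qed

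\subsection{Proof of Proposition \ref{p:finite}}\label{ss:pf-finite}
Below, $O(\cdot)$ involves constants depending only on $\bG$ and $\bT$.

\subsubsection*{Step 1}
Let $\psi_{B_1,B_2}(g_1,g_2)$ be the integral of $\de_{U_1T_0U_2}$ over $g_1^{-1}P_hg_2$. We claim that it vanishes unless
\[
\nu_{B_1}(g_1)-\nu_{B_2}(g_2)=O(h-\rmin).
\]
This is clear if $B_1=B_2$. Otherwise let $B_3$ be adjacent to $B_1$ and closer to $B_2$. Let $\be$ be the root of $B_1$ that is not a root of $B_3$. Then
\[
\psi_{B_1,B_2}(g_1,g_2)=\int_{z\in\Kb}\psi_{B_3,B_2}(g_1x_\be(z),g_2).
\]
Multiplying $g_1$ on the right by an element of $U_1$, we may assume that $g_1\in Pn$. Write $x_\be(\Kb)\cap n^{-1}Pn=x_\be(\varpi^j\cO)$. The set $g_1^{-1}P_hg_2$ is left invariant under $n^{-1}P_hn$. So Lemma \ref{l:rank-one}(a), applied to $-\be$, shows that only $z\in\varpi^{j-(h-r_\be)}\cO$ contribute. For such $z$, the element $x_\be(z)$ moves $n^{-1}o$ by $O(h-r_\be)$. Retractions do not increase distances, so the claim follows by induction.

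\subsubsection*{Step 2}
Let $S=Pn_1U\cap Pn_2\bar U$. Map $P_h\backslash S$ to the product of $P_h\backslash Pn_1U/T_0U$ and $P_h\backslash Pn_2\bar U/T_0\bar U$, which are homogeneous spaces of $P/P_h$. The fiber over $(g_1,g_2)$ is the quotient of
\[
\{(b_1,b_2)\in T_0U\times T_0\bar U\mid P_hg_1b_1=P_hg_2b_2\}
\]
by a free action of a connected pro-unipotent group. On this set, the sheaf $\int\Psi_h\,d\de_Y$ equals $\psi_{\bar B,B'}(g_2,F(g_1))\tens\cL(b_1)\tens\cL(b_2)^{-1}$. So the cohomology of the fiber is
\[
\sim\psi_{\bar B,B'}(g_2,F(g_1))\tens\psi_{B,\bar B}(g_1,g_2).
\]
Let $\nu,\bar\nu$ be the values of $\nu_B,\nu_{\bar B}$ on $S$. By Step 1, $\sH(S)_h=0$ unless $\nu-\bar\nu$ and $\bar\nu-F\nu$ are both $O(h-\rmin)$.

Since $\bT$ is elliptic, $1-F$ is invertible on the span of the coroots. So only finitely many $S\subset G^\kappa$ contribute, and they lie in $G_{Q_h}$ for a box $Q_h$ of the required width.

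\subsubsection*{Step 3}
Consider the closed subsets of $G$ on which $\br{\mu_a,\nu_B}\ge-c$ and $\br{\mu_a,\nu_{\bar B}}\le c$ for all $a$. By \eqref{e:cone}, each is a finite union of sets $S$, hence bounded. They exhaust $G$, and each is filtered by closed unions of sets $S$. Computing $\sH$ with these subsets and applying Step 2 gives both assertions. \qed

\subsection{Proof of Proposition \ref{p:compare}}\label{ss:pf-compare}
It suffices to compare the $P_h^F$-invariants for all large $h$. In Steps 1 and 2 we fix $R$ with $0\le R\le\rmin$ and put $Y^R=\bar UT_RU'$.

\subsubsection*{Step 1}
For a test family $\Psi$ on $S\times G$, let $\br{\Psi,m}$ be the cohomology of $R\Gamma_c(S,\int\Psi\,dm)$. We claim that
\begin{equation}\label{e:average}
\varprojlim_n\br{\Psi,\de_{V_n}\de_{Y^R}}\cong\br{\Psi,\de_{T_RU'}}[2D-2d].
\end{equation}
Choose a minimal gallery $B'=B_0,B_1,\dots,B_s=\bar B$. Let $\be_i$ be the root of $B_i$ that is not a root of $B_{i+1}$. The $\be_i$ are the roots of $V$. Put $m_i=\de_{U_iT_RU'}$, so that $m_{i+1}=\de_{x_{-\be_i}(\Kb)}m_i$.

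A test family is left invariant under small subgroups. So Lemma \ref{l:rank-one}, applied to $\be_i$ and to $-\be_i$, gives for large $n$
\[
\br{\Psi,\de_{\be_i}^{\ge-n}m_{i+1}}\cong\br{\Psi,m_i}[2d_{\be_i}],\qquad\br{\Psi,\de_{\be_i}^{=-n}m_{i+1}}=0 .
\]
The limit in \eqref{e:average} can be taken over the products of balls $\prod_ix_{\be_i}(\varpi^{-n_i}\cO)$. We take it one index at a time, starting with $i=s-1$ and treating the earlier coordinates as parameters of the test family. At each stage, the second formula shows that the system stabilizes and the first gives its value. This proves \eqref{e:average}.

Now let $\Xi$ have a slice $(Z,n_0)$, and take $h$ large. The map $Z\times V_n\to ZV_n$ is a $V_{n_0}$-torsor, and $\de_{Y^R}$ is right invariant under $F(V)\subset U'$. Hence
\[
H(ZV_n;\de_{Y^R})_h\tens\vol V_{n_0}\cong\br{\Psi_h,\de_{V_n}\de_{Y^R}},
\]
with $S=P_h\backslash Z$. So \eqref{e:average} yields
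\begin{equation}\label{e:sliced}
H(\widetilde\Xi;\de_{Y^R})\cong H(Z;\de_{T_RU'})\tens(\vol V_{n_0})^{-1}[2D-2d].
\end{equation}

\subsubsection*{Step 2}
Suppose that a closed set $\Xi\subset O_Q$ contains $X_Q^R$, is stable under $P^F\times T_RT_0^F$, and has a slice. Then $\widetilde\Xi$ is the intersection of an open and a closed subset of $G_Q$, and its complement consists of two locally closed parts.

Exhaust each part by the closed subsets where all $\val x'_a\ge-c$. Each of these is filtered by finitely many pieces on which $\nu_B$ and $\nu_{B'}$ are constant. The pieces have slices by Lemma \ref{l:slices}(a), and they miss the Lang preimage of $T_RU'$. By \eqref{e:sliced} they have no cohomology. Hence
\begin{equation}\label{e:localize}
H(G_Q;\de_{Y^R})\cong H(\widetilde\Xi;\de_{Y^R}).
\end{equation}
Note that \eqref{e:localize} does not use the slice for $\Xi$.

Choose this slice to be stable under $P^F\times T_RT_0^F$. Combine \eqref{e:localize} with \eqref{e:sliced} and Lemma \ref{l:basic}(b), cancel $\vol T_R$, and take $\te_0$-parts. This gives the asserted isomorphism.

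For thin $Q$ we use $R=0$ and $\Xi=O_Q$. For width less than $\rmin$ we use $R=\rmin$ and Lemma \ref{l:slices}(b).

\subsubsection*{Step 3}
Now assume (A). Lemma \ref{l:slices}(b) applies with $R=1$, but $\rmin$ may be $0$. We therefore need a more precise form of \eqref{e:average} for $Y=Y^0$.

Consider words for the Iwahori subgroup $I_n$, and put
\[
Y_n=Y\cap I_nU'=(\bar U\cap\bar U'\cap I_n)\,T_0U'.
\]
We have $e_{\bar B'}\de_{V_n}\de_Y\sim\br{\bar B',B,\bar B}\de_Y$. By the mirror image of Lemma \ref{l:unbounded}, this measure is carried by $I_nU'$. Hence
\begin{equation}\label{e:rect1}
e_{\bar B'}\,\de_{V_n}\,\de_{Y\setminus Y_n}=0 .
\end{equation}
Lemma \ref{l:words}, applied to $\br{\bar B',B,\bar B,B'}$ and $\br{\bar B',B'}$, gives
\begin{equation}\label{e:rect2}
e_{\bar B'}\,\de_{V_n}\,\de_{Y_n}\cong e_{\bar B'}\,\de_{T_0U'}[2D-2d].
\end{equation}
Indeed, each root $\be$ of $V$ contributes $2r_\be$ to the difference of lengths. It also contributes $2(d_\be-r_\be)$ through the volumes of $V_n$ and $\bar U\cap\bar U'\cap I_n$.

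A given test family absorbs $e_{\bar B'}$ once $n$ is large. So, for large $n$, the restriction map
\begin{equation}\label{e:restrict}
\varprojlim_{n'}\br{\Psi,\de_{V_{n'}}\de_Y}\longrightarrow\br{\Psi,\de_{V_n}\de_Y}=\br{\Psi,\de_{V_n}\de_{Y_n}}
\end{equation}
has source and target of the same finite dimension, by \eqref{e:average} and \eqref{e:rect2}. A finite dimensional inverse limit injects into its terms of large index. Hence \eqref{e:restrict} is an isomorphism for large $n$.

\subsubsection*{Step 4}
Take $\Xi\supset X_Q^1$ as in Lemma \ref{l:slices}(b), with a slice $(Z,n_0)$ stable under $P^F\times T_1T_0^F$. Put $\Omega=ZT_0$ and
\[
\cZ=\{(gt,\,t^{-1}F(t)T_1)\mid g\in Z,\ t\in T_0\}\subset G\times T_0/T_1 .
\]
After pullback by the Lang isogeny of $T_0/T_1$, the set $\cZ$ becomes $\{(g,t)\mid gt^{-1}\in Z\}$. Hence $\cZ V_n=\cZ\times^{V_{n_0}}V_n$ is closed in $\widetilde O_Q\times T_0/T_1$.

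Let $\tau:I_nU'\to T_0/T_1$ be the torus component. It is invariant under the pro-unipotent radical of $I_n$ on the left and under $U'$ on the right. Consider the space of pairs $(P_hg,y)$ with $g\in\widetilde O_Q$, $y\in Y$ and $gyF(g)^{-1}\in P_h$. Define a closed bounded subset $\cN$ of it by the conditions
\[
y\in Y_n,\qquad(g,\tau(y))\in\cZ V_n .
\]
Apply \eqref{e:rect2} to the restriction of $\Psi_h$ to the set where $(g,\tau(y))\in\cZ$. For large $n$, it shows that the cohomology of $\cN$ with coefficients in $\cL$ is that of
\[
\{(P_hg,y)\mid y\in T_0U',\ (g,\tau(y))\in\cZ,\ gyF(g)^{-1}\in P_h\},
\]
tensored with $(\vol V_{n_0})^{-1}[2D-2d]$. The latter set is the $T_0$-saturation of the set that defines $H(Z;\de_{U'})_h$. By the proof of Lemma \ref{l:basic}(b), the cohomology of $\cN$ is therefore
\[
\bt\tens H(X_Q)[\te_0]_h[2D-2d].
\]
By \eqref{e:localize} we have $H(G_Q;\de_Y)\cong H(\widetilde O_Q;\de_Y)$. It remains to show that restriction from $H(\widetilde O_Q;\de_Y)_h$ to the cohomology of $\cN$ is an isomorphism for large $n$.

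\subsubsection*{Step 5}
For large $n$, the second condition defining $\cN$ can be replaced by $g\in\Omega V_n$. It clearly implies this condition. Conversely, let $y\in Y_n$ and $g=g_0v$, with $g_0\in\Omega$ and $v\in V_n$. Write $vyF(v)^{-1}=\bar uy_0$ with $\bar u\in\bar U'\cap I_n$ and $y_0\in T_0U'$. Then $\tau(y_0)=\tau(y)$. Since $\bar u$ is small and $\Omega$ is bounded, $g_0y_0F(g_0)^{-1}\in P_h$.

Choose $t\in T_0$ with $t^{-1}F(t)T_1=\tau(y)$. The coset $P_hg_0t^{-1}$ meets the Lang preimage of $T_1U'$, so $g_0t^{-1}\in\widetilde\Xi\cap\Omega$. This bounded set lies in $ZV_n$ for large $n$. Hence $(g,\tau(y))\in\cZ V_n$.

Filter $O_Q$ by finitely many locally closed constructible pieces $\Xi'$ with slices $Z'$, such that each $\widetilde\Xi'$ lies in $\Omega V$ or is disjoint from it. This is possible by Lemma \ref{l:slices}(a) and Chevalley's theorem. We choose the filtration first, then $h$, and then $n$.

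If $\widetilde\Xi'$ is disjoint from $\Omega V$, no point of $\cN$ lies over it. It also misses the Lang preimage of $T_0U'$, so $H(\widetilde\Xi';\de_Y)=0$ by \eqref{e:sliced}.

Otherwise $\widetilde\Xi'\cap\Omega V_n=Z'V_n$ for large $n$. The part of $\cN$ over $\widetilde\Xi'$ is then given by $g\in Z'V_n$ and $y\in Y_n$. Restriction to it is the isomorphism \eqref{e:restrict}. The five lemma completes the proof. \qed

\subsection{Proof of Proposition \ref{p:depth}}\label{ss:pf-depth}
By \cite[Thm.~5.2]{MP}, an irreducible representation of depth $s>0$ contains a nondegenerate character $\chi$ of $(J/J_+)^F$. Here $J\supset J_+$ are the Moy--Prasad groups of depths $s$ and $s+$ at some $F$-fixed point. Nondegeneracy means that the linear form on $J/J_+$ defining $\chi$ is semistable for the reductive quotient at that point.

Since $G^F$ acts cocompactly on its reduced building, there is a constant $c$ such that, if $s>c$, we may assume $P_{s+c}\subset J_+\subset J\subset P$. So it suffices to show that no such $\chi$ with $s>\max(r,c)$ occurs in $H(X_Q)[\te_0]$ for a thin box $Q$.

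Choose a slice $Z$ for $O_Q$ that is stable under $J\times T_0$. Let $\cL_\chi$ be the Artin--Schreier sheaf of $\chi$, with the appropriate sign. Up to a shift, the $\chi$-part of $H(Z;\de_{T_0U'})$ is the integral of $\cL_\chi(gyF(g)^{-1})\tens\cL(y)$ over the pairs $(g,y)\in Z\times T_0U'$ with $gyF(g)^{-1}\in J$.

For fixed $g$, the admissible $y$, if any, form a coset of the connected group $g^{-1}Jg\cap B'$. The sheaf $\cL$ is trivial on this group, because $s>r$. So the integral over $y$ vanishes unless the linear form kills the image of $J\cap gB'g^{-1}$. Suppose that it does. Choose an apartment that contains the given point and has $gB'g^{-1}$ at infinity. The weights of the form for the corresponding torus lie in an open half-space, so the form is unstable. Hence the integral vanishes for nondegenerate $\chi$. \qed

\subsection{Proof of Theorem \ref{t:main}}\label{ss:pf-main}
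The ind-scheme $X$ is the disjoint union of its parts $X^\kappa$ in the $F$-stable sheets. Fix $h>r$. By Propositions \ref{p:finite} and \ref{p:compare}, the thin boxes outside $Q_h$ contribute nothing to $H(X^\kappa)[\te_0]_h$. So the limits defining this space stabilize, and
\[
H(X^\kappa)[\te_0]_h\cong H(X_{Q_h})[\te_0]_h .
\]
In particular it is finite dimensional.

Suppose that Proposition \ref{p:compare} applies to $Q_h$. Together with Propositions \ref{p:finite} and \ref{p:loop}, it gives
\[
H(X^\kappa)[\te_0]_h\cong\Bigl(\prod_{\ga\in(G^\kappa\cap G^F)/P^F}\ga\sg_\te\Bigr)_h[d].
\]
The central group $\varpi^{\Lambda^F}$ permutes the $F$-stable sheets freely, with finitely many orbits. Summing over representatives of the orbits, we obtain an isomorphism of graded $P^F$-modules
\begin{equation}\label{e:final}
H(X)[\te]_h\cong(\pi_\te)_h[d].
\end{equation}
Without any assumption, we can cut $Q_h$ into thin boxes. This gives \eqref{e:final} for Euler characteristics, and proves the last assertion of the theorem.

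If \eqref{e:final} holds for one $h>r$, then $H_d(X)[\te]$ contains $\sg_\te$ as a representation of $T^FP^F$. Frobenius reciprocity gives a nonzero map $\pi_\te\to H_d(X)[\te]$, which is injective by Theorem \ref{t:parahoric}(b). By comparison of dimensions, its cokernel and the spaces $H_i(X)[\te]$ with $i\ne d$ have no nonzero $P_h^F$-fixed vector whenever \eqref{e:final} holds at level $h$.

Under (A) this is so for all $h>r$, and these smooth representations vanish. Under (B), with $C_0>C_1C_2$, take $h=r+C_2$. The width of $Q_h$ is then at most $C_1(r-\rmin+C_2)<\rmin$. So \eqref{e:final} holds for this $h$, and the representations vanish by Proposition \ref{p:depth}. \qed

\end{document}
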